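# Finite-time blow-up for the Maxwell–Klein–Gordon equation in dimensions seven and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Maxwell–Klein–Gordon equation on $\mathbb R^{1+n}$, $n\ge7$, has smooth compactly supported data whose solutions blow up in finite time. The singularity is a large, nearly free electromagnetic wave, sustained by the radiation of infinitely many thin charged shells that the wave itself accelerates. The proof is not computer-assisted.

## 1. Introduction

With $D=\partial+iA$, $F=dA$ and signature $(-,+,\dots,+)$, the Maxwell–Klein–Gordon equation is
$$D^\alpha D_\alpha\phi=0,\qquad \partial^\beta F_{\alpha\beta}=-J_\alpha,\qquad J=\operatorname{Im}(\bar\phi D\phi).\tag{MKG}$$

Smooth solutions are global for $n=3$ [EM, KM]. In the energy-critical dimension $n=4$, this was proved for small energy in [KST], and for all energies by Krieger–Lührmann [KL] and Oh–Tataru [OT]. For $n\ge6$, small critical data give global solutions [RT]. The introduction of [KL] singles out large data in the supercritical range $n\ge5$ as beyond the available methods.

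Blow-up is now known for several other defocusing supercritical equations [T, MRRS, SWZ1, SWZ2, BC, CIP]. I know of no blow-up theorem stated for (MKG), but one follows from the computer-assisted work of Cadiot–Ionescu–Palasek [CIP]. They construct a real blow-up solution of $\Box u=u^3$ on $\mathbb R^{1+9}$, and $\phi=A_{10}=u$ then solves (MKG). So the best previously available range is $n\ge10$.

**Theorem 1.** *Let $n\ge7$. There are data $(A_j,F_{0j},\phi,D_0\phi)\in C_c^\infty(\mathbb R^n)$, satisfying the Gauss constraint and of arbitrarily small energy, for which (MKG) has no global smooth solution.*

The dimensions $n=5,6$ remain open, and no stability of the blow-up is claimed.

Take fields depending only on $(t,x_1,\dots,x_5)$, put $b=A_6+iA_7$, and set $A_j=0$ for $j>7$. Then (MKG) becomes the following system on $\mathbb R^{1+5}$:
$$D^\alpha D_\alpha\phi=|b|^2\phi,\qquad \Box b=|\phi|^2b,\qquad \partial^\beta F_{\alpha\beta}=-J_\alpha.\tag{1.1}$$
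This is a defocusing gauge theory in its lowest supercritical dimension.

**Theorem 2.** *For some $t_0<0$ and $\vartheta>0$, system (1.1) has a smooth radial solution on $\{t_0\le t<0,\ |x|\le(1+\vartheta)|t|\}$ with*
$$|b|\asymp|t|^{-13/12},\qquad|\phi|\lesssim|t|^{-1}.$$

**The mechanism.** Since $|b|\gg|t|^{-1}$, the field $\phi$ behaves like charged dust of mass $|b|$. A free wave $b$ of this size needs incoming radiation that is singular on the light cone. We let the dust produce that radiation, one scale at a time.

A thin shell that passes a point of the cone where $b$ almost vanishes moves almost at the speed of light. It emits an incoming pulse of much smaller scale, whose shape we control. The shells are stored near a neutral periodic orbit, and neutrality is what allows infinitely many of them in a $C^\infty$ solution.

Using a fluid limit, and solving backwards from an approximate solution, follows [MRRS, SWZ1]. The dust limit goes back to Dirac [D]. Section 7 uses a form of modulated energy; compare [S].

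## 2. The dust system

Until Section 8 the space dimension is five, and $n$ denotes a density. Put $u=t-r$, $v=t+r$, $\psi=r^2b$ and $F=E\,dt\wedge dr$. Write
$$\phi=ze^{i\Theta},\qquad U=d\Theta+A=-(q\,du+p\,dv),\qquad 4pq=|b|^2,\quad p,q>0,$$
and set $c=q/p$, $L=\partial_u+c\,\partial_v$. The equation for $\phi$ becomes
$$\mathcal Tz:=(2U\cdot\nabla+\operatorname{div}U)z=i\Box z,\qquad U\cdot\nabla=2pL.\tag{2.1}$$

A real solution $z_0$ of $\mathcal Tz_0=0$ corresponds to a function $Q$ with $LQ=0$ and $Q_v=r^4pz_0^2$. Write $r^4E=Q+Q_1$ and $Y=p/\bar\psi$. The equation for $b$, the identity $dU=F$, and the Gauss law read
$$\psi_{uv}+\frac{\psi}{2r^2}=YQ_u+\mathfrak s_1,\qquad \mathfrak s_1=-\tfrac14(|z|^2-z_0^2)\psi,\tag{2.2}$$
$$L(p^2)=r^{-4}G,\qquad G=\operatorname{Re}(\bar\psi\psi_v)-|\psi|^2/r-p(Q+Q_1),\tag{2.3}$$
$$Q_1=\int_0^r\big[(|z|^2-z_0^2)(p+q)-\operatorname{Im}(\bar z\,\partial_tz)\big]r'^4\,dr'.\tag{2.4}$$

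**Scaling conventions.** Fix $\ell=11/12$ and $\varepsilon=1/12$. Give $\psi$ degree $\ell$; give $b,p,q$ degree $\ell-2$; give $Q,Q_1$ degree $\ell+1$; and give $z$ degree $-1$. Then $\mathfrak s_1$, $Q_1$ and $i\Box z$ are formally of relative size $h=|t|^\varepsilon$.

A ratio $\Lambda>1$ is fixed below, and $\lambda_k=\Lambda^{-k}$. A function is *periodic* if it is homogeneous of its degree under dilation by $\Lambda$.

Estimates are written for $\Lambda^{-1/2}\le|u|\le\Lambda^{1/2}$, and are asserted uniformly for all periods after rescaling. The space $W^m$ is $W^{m,\infty}$ in this sense. *Flat* means $O(|t|^M)$ for every $M$.

**Retarded solutions.** For a source $\mathfrak s$ vanishing near $r=0$, the equation $\psi_{uv}+\psi/(2r^2)=\mathfrak s$ has the solution
$$\psi=\int_u^v\Big[\Big(1-\frac{v-w}r\Big)I(u,w)+\frac{(v-w)(w-u)}r\tilde I(u,w)\Big]dw,\tag{2.5}$$
where
$$I(u,w)=\int_{-\infty}^u\mathfrak s(u',w)\,du',\qquad\tilde I(u,w)=\int_{-\infty}^u\frac{\mathfrak s(u',w)}{w-u'}\,du'.$$
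Near the axis, $I$ and $\tilde I$ depend only on $w$, and
$$b=\int_{-1}^1(1-s^2)\big(\tfrac12I'+\tilde I\big)(t+rs)\,ds.\tag{2.6}$$
Taking $I=H(w)$ and $\tilde I=0$ gives a free wave $\Psi[H]$. The function $H$ has degree $\ell-1$.

If $LQ=0$, integration by parts gives, for Lipschitz $Z$,
$$\begin{aligned}\partial_v\int_{-\infty}^uZQ_u\,du'&=ZQ_v+\int_{-\infty}^u(c^{-1}LZ)\,Q_u\,du',\\ \partial_u\int_u^vZQ_v\,dv'&=ZQ_u+\int_u^v(LZ)\,Q_v\,dv'.\end{aligned}\tag{2.7}$$
Hence $\psi_{vv}-YQ_v$ is controlled by the mass of the dust, regardless of its density. Since $\operatorname{Re}(\bar\psi Y)=p$, the density $Q_v$ cancels in $G_v$. This cancellation is what permits very thin shells.

## 3. The reference wave

Let $\mathcal N_k$ be the point $(u,v)=(-\lambda_k,0)$. We call these points *nodes*, and write $\xi=u+1$.

Put $k_1(y)=\operatorname{sgn}(y)|y|^{-1/3}$ and $k_2(y)=|y|^{-2/3}$. For $w<0$ and $\operatorname{Re}\zeta=\ell$, beta integrals give
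$$\begin{aligned}
k_1*y_+^{\zeta-5/3}&=-B(\zeta-\tfrac23,1-\zeta)\,|w|^{\zeta-1},\\
k_1*y_-^{\zeta-5/3}&=\big[B(\tfrac23,1-\zeta)-B(\tfrac23,\zeta-\tfrac23)\big]|w|^{\zeta-1},\\
k_2*y_-^{\zeta-4/3}&=m(\zeta)|w|^{\zeta-1},
\end{aligned}\tag{3.1}$$
where $y_\pm=\max(\pm y,0)$ and $m(\zeta)=C\,\Gamma(1-\zeta)\Gamma(\zeta-\frac13)\sin\pi(\zeta-\frac16)$ with $C>0$.

**Lemma 3.** *Let $M(\zeta)=\zeta(\zeta+1)/(1-\zeta)$. For small $\nu>0$, put $\Lambda=e^{2\pi/\nu}$ and*
$$H_*=-i\big[M(\ell)|w|^{\ell-1}-M(\ell+i\nu)|w|^{\ell-1+i\nu}\big].$$

*(a) $\operatorname{Im}H_*=-k_2*\tilde n$, where $\tilde n$ is smooth, positive and periodic of degree $\ell-\frac43$ on $y<0$, and zero on $y>0$.*

*(b) In the closed cone, $r^{-2}\Psi[H_*]$ vanishes only at the nodes. At $\mathcal N_0$ we have $\partial_u\Psi[H_*]=\nu$, and nearby $|\Psi[H_*]|\gtrsim|\xi|+|v|^\ell$.*

*Proof.* (a) By (3.1), it suffices that $|m/M|(\ell+i\nu)>(m/M)(\ell)$. This holds for small $\nu$ because
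$$\Big(\log\frac mM\Big)''(\ell)=(\log\Gamma)''(\tfrac{13}{12})+(\log\Gamma)''(\tfrac7{12})-2\pi^2+\frac1{\ell^2}+\frac1{(\ell+1)^2}<\frac{\pi^2}6+\frac{\pi^2}2-2\pi^2+2<0.$$

(b) With $y=v/u$, we have $\Psi[M(\zeta)|w|^{\zeta-1}]=|u|^\zeta\Phi_\zeta(y)/(1-y)$, where
$$\Phi_\zeta=\zeta(\zeta+1)\int_y^1s^{\zeta-2}(s-y)(1-s)\,ds=1-y^{\zeta+1}-(\zeta+1)\,y\int_y^1s^{\zeta-2}ds.$$
On the cone this gives $\Psi[H_*]=-i|u|^\ell(1-|u|^{i\nu})$. Inside the cone we show $|\Phi_{\ell+i\nu}|>\Phi_\ell$.

For $y\ge e^{-2}$, the variance of $\log s$ under any probability measure on $[y,1]$ is at most $1$. The first formula gives
$$|\Phi_{\ell+i\nu}/\Phi_\ell|^2\ge(1+\nu^2/\ell^2)(1-\nu^2)>1,$$
uniformly up to the axis.

For $y=e^{-T}$ with $T\ge2$, replacing $\zeta=\ell$ by $\ell+i\nu$ multiplies the squared modulus of the last term in the second formula by
$$\Big(1+\frac{144\nu^2}{529}\Big)\frac{\varepsilon^2}{\varepsilon^2+\nu^2}\Big(1+\frac{\sin^2(\nu T/2)}{\sinh^2(\varepsilon T/2)}\Big)\le\Big(1+\frac{144\nu^2}{529}\Big)\Big(1-\frac{\nu^2}{433(\varepsilon^2+\nu^2)}\Big)<1.$$
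Thus $|1-\Phi_{\ell+i\nu}|<1-\Phi_\ell$.

Near the node, $\Psi[H_*]=\nu\xi-\int_v^0H_*+O(\xi^2+|v|)$. The lower bound follows because $\operatorname{Im}H_*\asymp-|w|^{\ell-1}$. ∎

For a given $b$, a *worldline* is a solution of
$$\frac{dv}{du}=\frac{|b|^2}{4p^2},\qquad\frac{d(p^2)}{du}=\tfrac12\partial_v|b|^2.$$
It is a timelike geodesic of $-|b|^2du\,dv$. A *field* is a function $p(u,v)$ whose characteristics are worldlines, and $p_v$ is its *slope*.

**Proposition 4.** *There is a smooth periodic $H_0$ with $\operatorname{Im}H_0=\operatorname{Im}H_*$ for which Lemma 3(b) holds, and for which the following exist.*

*(i) A periodic worldline $\gamma_0$ in $0<v/u<1$, and a periodic $C^6$ field $p_0$ near it, with return map $\tau(x)=x+x^2+O(x^3)$. Here $x$ increases with $v$.*

*(ii) A worldline $\gamma_1$ of this field, backward asymptotic to $\gamma_0$ from $x>0$, which is disjoint from its dilates and reaches $\mathcal N_0$ with $p\to p_*\in(0,\infty)$. The field continues along $\gamma_1$ without focal points, and $|\partial_vp_0|\lesssim\xi^{-2}$ on $\gamma_1$ near the node.*

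*Proof.* **Pulses.** Let $f_1$ be a real bump function of integral zero, analytic in the interior of its support. Add $d^{-1}f_1'((w-w_0)/d)$ and all its dilates to $H$. Each such pulse adds to $\psi$ the real function
$$f_1\Big(\frac{v-w_0}d\Big)+f_1\Big(\frac{u-w_0}d\Big)+O(d/r),$$
supported in one incoming and one outgoing strip of width $O(d)$.

Crossing a single strip changes the worldline flow by $O(d)$ in every $C^m$, and creates no focal point. Indeed, in an outgoing strip the equations for $(v,p)$ have bounded $(v,p)$-derivatives. In an incoming strip use $(u,q)$, with $v$ as time.

**Kickers.** A *kicker* at $(u_0,v_0)$ consists of a pulse $f_1$ at $v_0$ and a pulse $f_2$ at $u_0$. Magnify the box where the two strips cross by $d^{-1}$, with coordinates $(U,V)$. As $d\to0$, $\log|b|^2$ converges smoothly to $\mathfrak m(f_1(V)+f_2(U))$, where $\mathfrak m(s)=\log|b(u_0,v_0)+s/r^2|^2$.

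Along worldlines, $d\log p=\partial_v\log|b|^2\,dv$. So a worldline entering along $V=cU+X$ has $\log p$ changed by
$$\Delta(X)=\mathfrak m''(0)\int f_2\Big(\frac{V-X}c\Big)f_1'(V)\,dV+\text{cubic terms}.$$
Here $\mathfrak m''(0)\ne0$ if $|\operatorname{Re}b|\ne|\operatorname{Im}b|$. The derivatives of a bump function are linearly independent. Therefore, with pulses of small amplitude $a$, a three-parameter family of $f_1$ realizes all values of $(\Delta,\Delta',\Delta'')(0)$ in a ball of radius comparable to $a^2$, nondegenerately.

**Chains.** Call a point *good* if:

- $|\operatorname{Re}b|\ne|\operatorname{Im}b|$ there;
- $\operatorname{Im}H_*'$ is nonzero at $u$ and at $v$;
- neither $u$ nor $v$ equals any $-\lambda_k$.

Good points form an open dense set. This follows from $\partial_v^2(r\Psi[H])=rH'(v)$, since $\operatorname{Re}H\pm\operatorname{Im}H$ is nowhere locally constant.

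Approximate a given compact timelike curve by a broken worldline with good corners and segments too short to have conjugate points. Round each corner inside the good set, and subdivide. This produces a broken worldline with arbitrarily small corners, all in a fixed compact set of good points.

Put the corners $(u_i,v_i)$ in general position. Then the numbers $u_i,v_i$ are distinct modulo dilation, and the corresponding null lines do not meet on the curves under consideration, except at the corners.

Place a kicker of width $d$ at every corner. Its amplitude is as small as we like, so Lemma 3(b) persists away from the axis. Near the axis it persists because $\operatorname{Im}b$ is unchanged, and is nonzero in the strips by (2.6).

Fix a point $O_i$ just before the $i$-th box. In magnified coordinates, bounded slopes are $O(d)$. Suppose a field has value $p_i$ and slope $S_i$ at $O_i$. By the implicit function theorem, two kicker parameters can be chosen so that the field leaves the box with a prescribed value $p_i'$ near that of the next segment, a prescribed slope $S_i'$, and no focal point.

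Fix $S_i'$ so that the next segment has no focal point. Require arrival at $O_{i+1}$ with value $p_{i+1}$ and slope $S_{i+1}$. At $d=0$ these equations for $(p_i',p_{i+1},S_{i+1})$ decouple and have a nondegenerate solution. They converge uniformly as $d\to0$, so Brouwer degree gives a solution for small $d$.

**Proof of (i).** Apply this to the curve $v/u=1/2$, which is closed modulo dilation. By varying one slope $S_i'$, the expansion of the field along that segment can be given any positive value without creating focal points. We may therefore add the equation that the multiplier along the field is $1$.

The flow preserves $dv\wedge dp$, so the rescaled return map has determinant $\Lambda^{-\varepsilon}$. The center manifold theorem gives the field $p_0$.

Use the third parameters to make every $\Delta''(0)<0$. Then $\partial_v^2p_0$ receives a negative jump of order $d^{-2}$ in each box, and otherwise obeys a linear equation that contracts over a period. So $\partial_v^2c$ is positive and of order $d^{-2}$ outside the strips. The boxes and strips contribute only $O(d^{-1})$ to $\tau''(0)$. Hence $\tau''(0)>0$, and we normalize $x$.

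With $\pi$ measuring $p-p_0$, the linearized return map is
$$(x,\pi)\mapsto(x-A\pi,\ \Lambda^{-\varepsilon}\pi),\qquad A>0,\tag{3.2}$$
because $c$ decreases with $p$. In particular, varying one kick unfolds the saddle-node transversally.

**Worldlines near the node.** Where $|v|\asymp|\xi|^3$, write $|b|^2=16\nu^2\xi^2(1+e)$. Then $(\xi\partial_\xi)^je=O(|\xi|)$. These bounds are uniform in the widths of incoming pulses, and outgoing pulses avoid the node.

For $\Xi=\frac43\nu^2\xi^3$ and $\tilde p=p/(1+e)$, the worldline equations are
$$\frac{d\Xi}{dv}=\tilde p^2(1+e),\qquad\frac{d\log\tilde p}{dv}=-\frac{\partial_\xi e}{1+e}\,\frac{d\xi}{dv}=O(|v|^{-2/3}).$$
A contraction in $(\Xi/v,\tilde p)$ gives one worldline ending at the node for each $p_*>0$. These worldlines locally foliate, and they depend continuously on the pulses by dominated convergence.

The variational equations have the form
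$$\delta\Xi'=O(|v|^{-2/3})\delta\Xi+O(1)\delta\tilde p,\qquad\delta\tilde p'=O(|v|^{-5/3})\delta\Xi+O(|v|^{-2/3})\delta\tilde p.$$
On a short final segment they have solutions with $\delta\Xi\asymp1$ and $\delta\tilde p=O(|v|^{-2/3})$, stably under perturbation. These give fields without focal points and with slope $O(\xi^{-2})$.

**Proof of (ii).** Start on a worldline of $p_0$ with small $x>0$. Continue it by a timelike curve on which $v/u$ drops quickly below its values on the preceding period and then decreases. End with a final segment as above. This curve is disjoint from its dilates and from $\gamma_0$.

Apply the chain construction again, with a new and much smaller width $d$, aiming the last segment at the node. The return map near $\gamma_0$ changes by $O(d)$ in $C^m$. Restore the saddle-node by adjusting one of the first kickers. The center manifold changes continuously, so the degree argument still applies. ∎

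Set $\mu_0=\nu/p_*$ and $c_0=4\mu_0^2$.

## 4. What a shell can emit

Let $s(\cdot)$ be the inverse of $s\mapsto c_0(s^3/3+s)$. For real $n\in C_c^\infty(\mathbb R)$, define
$$e[n](w)=-\frac1{\mu_0}\int\frac{n(y)\,dy}{s(w-y)-i}.$$
This will be the wave emitted by a shell of density $n$.

For functions on $w<0$, put $e^\lambda(w)=\lambda^{\ell-1}e(w/\lambda)$ and
$$\|e\|=\sum_{j\in\mathbb Z}\ \max_{m\le3}\ \sup_{\Lambda^j\le|w|\le\Lambda^{j+1}}|w|^{1-\ell+m}|e^{(m)}(w)|.$$
Define $\|e\|_\infty$ with a supremum over $j$ in place of the sum, and put $\Pi e=\sum_ke^{\lambda_k}$. Since $|e[n]^{(m)}|\lesssim(1+|w|)^{-1/3-m}$, the norm $\|e[n]\|$ is finite.

**Lemma 5.** *(a) Every complex $H\in C_c^\infty(-\infty,0)$ is a $\|\cdot\|$-limit of finite sums of functions $e[n]^{\lambda_k}$.*

*(b) Let $J$ be a bounded interval. There is $c_J>0$ such that $H_0$ is a $\|\cdot\|_\infty$-limit of functions $\Pi e[n]$ with $n\ge0$, $\sqrt n\in C_c^\infty$, and $n\ge c_J$ on $J$.*

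*Proof.* At infinity, the real and imaginary parts of $1/(s(y)-i)$ are asymptotic to positive multiples of $k_1$ and $k_2$. Therefore, as $\lambda\to\infty$ through powers of $\Lambda$,
$$e\big[\lambda^{\ell-5/3}n(\cdot/\lambda)\big]^{1/\lambda}\to-C_1k_1*n,\qquad\operatorname{Im}e\big[\lambda^{\ell-4/3}n(\cdot/\lambda)\big]^{1/\lambda}\to-C_2k_2*n\tag{4.1}$$
in $\|\cdot\|$. To see the convergence, put the derivatives on $n$ for bounded $w$, and on the kernel for large $|w|$.

(a) Functions whose Mellin transform on the line $\operatorname{Re}\zeta=\ell$ is smooth and compactly supported are dense. The first and third multipliers in (3.1) do not vanish on that line. So each real function of this kind equals $k_1*n$, and also $k_2*n'$, for densities that are Schwartz in $\log|y|$ after removing their powers. Truncate these densities. The first limit in (4.1) gives all real functions, and the second then gives all imaginary ones.

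(b) Let $\mathcal K$ be the closed cone generated by the $\Pi e[n]$ with $n\ge0$. By (4.1) and a partition of unity, $\mathcal K$ contains $-k_1*n'$ for every smooth periodic $n'\ge0$ of degree $\ell-\frac53$.

At $\zeta=\ell>5/6$, the first two multipliers in (3.1) have opposite signs. So $\mathcal K$ contains $\pm|w|^{\ell-1}$. Adding a large multiple of the pure power to a trigonometric density makes it positive. Hence $\mathcal K$ contains every smooth real periodic function.

By (4.1), $\mathcal K$ then contains $-ik_2*n'$ for every smooth periodic $n'\ge0$ of degree $\ell-\frac43$.

Let $\chi\ge0$ be a bump function equal to $1$ on $J$. Since $1/m$ grows polynomially on our line, $\operatorname{Im}\Pi e[\chi]=-k_2*n''$ with $n''$ smooth and periodic on $y<0$. By Lemma 3(a), $H_0-c_J\Pi e[\chi]\in\mathcal K$ for small $c_J$.

Finally, to obtain a smooth square root, replace $n$ by $(n+\epsilon)\tilde\chi^2$, where $\tilde\chi=1$ on $\operatorname{supp}n$. ∎

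## 5. The fixed point

### 5.1. Perturbed fields and controls

We solve $L(p^2)=r^{-4}G$, with $c=|\psi|^2/(4r^4p^2)$, treating $\psi$ and $G$ as given. Suppose they are $O(\delta)$-close to the reference values, in the sup norm and in the Lipschitz norm in $v$.

Put $\sigma=-\log|u|$. Near $\gamma_0$ choose a periodic coordinate $x$ in which the reference flow is $dx/d\sigma=D(\sigma,x)=O(x^2)$. The linearization of the field equation is $\partial_u\dot p+\partial_v(c\dot p)=0$. Hence $\pi=|u|^\varepsilon(p-p_0)\,\partial v/\partial x$ satisfies
$$\pi_\sigma+(D+F_1)\pi_x=-\varepsilon\pi+F_2,\tag{5.1}$$
with $F_1=O(|\pi|+\delta)$, $F_2=O(|x\pi|+\pi^2+\delta)$, and corresponding bounds for first derivatives in $(x,\pi)$.

Multiply $D,F_1,F_2$ by a cutoff that equals $1$ for $|x|\le r_0$ and vanishes for $|x|\ge2r_0$, with $r_0$ small. Integrate (5.1) and its $x$-derivative along characteristics from $\sigma=-\infty$. The damping gives a unique small solution, with $|\pi|+|\pi_x|\lesssim\delta$. Its flow distorts distances at an exponential rate much smaller than $\varepsilon$.

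Let $\tau_k$ be the flow map from the slice $u=\lambda_ku_*$ to the next one; $u_*$ is chosen below. The field continues from this *tube* along each dilate of $\gamma_1$.

Let $\chi_k$ be dilates of a cutoff supported near $\mathcal N_0$ and equal to $1$ close to it. For a free wave $\psi$ near $\Psi[H_0]$, use as coefficients
$$\psi^\sharp=\psi-\sum\chi_k\psi(\mathcal N_k),\qquad G=\operatorname{Re}(\bar\psi^\sharp\psi_v)-|\psi^\sharp|^2/r.$$
Let $\mathcal C$ be the linearization at $H_0$ of
$$H\mapsto\Big(\psi(\mathcal N_k),\ \frac{\psi_u}p(\mathcal N_k),\ \tau_k(0),\ \tau_k'(0)\Big)_{k\in\mathbb Z}\in\ell^\infty(\mathbb Z;\mathbb R^6).$$
It is bounded for $\|\cdot\|_\infty$. Indeed, on $\gamma_1$ near the node we have $|\dot\psi^\sharp|\lesssim|\xi|$, $|\dot\psi_v|\lesssim|\xi|^{-1}$ and $|\partial_vp_0|\lesssim\xi^{-2}$. So the equation for $\dot p$ has bounded coefficients and source. The response to a compactly supported perturbation decays exponentially in $|k|$.

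**Lemma 6.** *If the second width $d$ in Proposition 4 is small, there are $H_1,\dots,H_6\in C_c^\infty(-\infty,0)$ such that*
$$\mathcal Ma=\mathcal C\Big(\sum_{k,i}a_{k,i}H_i^{\lambda_k}\Big)$$
*is invertible in the algebra of convolutions with $\ell^1$ kernels.*

*Proof.* Take two pulses with $\dot\psi(\mathcal N_0)=1$ and $i$. Their waves vanish at the other nodes.

Take two more with $\dot\psi(\mathcal N_0)=0$ and $\dot\psi_u(\mathcal N_0)=1$ and $i$, with $\dot H$ bounded and very narrow. Their effect on $p(\mathcal N_k)$ is small by dominated convergence. Their effect on $\tau_k$ is small by the estimate for single strips.

For the last two, choose an outgoing strip of the second stage, and put $u_*$ just before its crossing with $\gamma_0$. Send a real incoming pulse $f_1$ of width $d$ through that crossing. By general position, its wave vanishes near the nodes, and its other crossing with $\gamma_0$ has effect $O(d)$.

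Its linearized kick is the pairing of $f_1'$ with the translate by $X$ of a nonzero bump function. We can therefore prescribe $\dot\Delta(0)$ and $\dot\Delta'(0)$. This gives two perturbations of the return map.

- The first adds $1$ to $\pi$ at the orbit, up to $o(1)$, and has bounded first derivative.
- The second has amplitude $O(d)$, and adds $x$ to $\pi$ up to $o(1)$ in the $1$-jet.

By (3.2), their diagonal responses in $(\tau_k(0),\tau_k'(0))$ are $-A\sum_{j\ge0}\Lambda^{-\varepsilon j}a_{k-j}$. This convolution is invertible. So $\mathcal M$ is a small perturbation of an invertible block triangular operator. ∎

### 5.2. Parameters and unknowns

By Lemma 5(a), we may replace each $H_i$ by a finite sum of dilates of functions $e[n_{ij}]$, keeping $\mathcal M$ invertible. Let $J$ contain the supports of all the $n_{ij}$ in its interior. Now choose, in this order:

1. a small $\delta>0$;
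2. a density $n$ from Lemma 5(b) with $\|\Pi e[n]-H_0\|_\infty\le\delta^2$;
3. a small $\kappa>0$ with $\kappa^3$ a power of $\Lambda$;
4. a small $|t_0|$.

Below, $o(1)$ refers to $\kappa\to0$. Put $\eta=\kappa^{3\ell-2}$.

For $\|a\|_{\ell^\infty}\le\delta$, add to $n$ the appropriate combinations of the $n_{ij}$. This gives densities $n_k\ge0$, with uniformly smooth square roots, such that
$$H_a:=\sum_ke[n_k]^{\kappa^3\lambda_k}=\Pi e[n]+\sum_{k,i}a_{k,i}H_i^{\lambda_k}.$$
Let all $n_k$ be supported in $|y|<y_0$.

We work on $\mathcal D=\{v\le\kappa^3|u|\}$, a cone slightly larger than the light cone. Let $\mathcal D'$ be $\mathcal D$ with a thin cone around the axis removed. Put
$$\omega=2\kappa^3-v/|u|,\qquad\rho=\min(1,|\xi|+\omega^{1/3}),\qquad\psi_a=\Psi[H_a](u,v-2\kappa^3|u|).$$

A *state* is a triple $(a,f,g)$ with $\|a\|_{\ell^\infty}\le\delta$, $f\in C^1(\mathcal D';\mathbb C)$ and $g\in L^\infty_{\rm loc}(\mathcal D';\mathbb R)$, satisfying
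$$|f|+|f_u|+\omega^{1/3}|f_v|+\rho^{-1}|f_u-f_u(\mathcal N_0)|\le\delta^2,\qquad|g|+\rho^3|g_v|\le\delta^2.\tag{5.2}$$

### 5.3. The map

**The field.** Set $\psi=\psi_a+f$ and
$$d_k^1=(\psi-i\kappa\psi_u)(\mathcal N_k),\qquad\psi^\sharp=\psi-\sum\chi_kd_k^1,$$
$$G=\operatorname{Re}(\bar\psi^\sharp\,\partial_v\psi_a)-|\psi^\sharp|^2/r+g.$$
Solve for $p$ with coefficients $(\psi^\sharp,G)$ as in §5.1, up to $\xi=-\xi_0$. Here $\xi_0$ is small and depends only on the reference wave.

After that, use the cusp
$$\big\{\xi\ge-\xi_0,\ \ |v-c_0\xi^3/3|\le c_0|\xi|^3/6+R\kappa^3\big\}\cap\mathcal D,\qquad R\gg1+y_0.$$
In the cusp $\rho\asymp|\xi|+\kappa\asymp\omega^{1/3}$, and
$$\psi^\sharp=\psi_u(\mathcal N_0)(\xi+i\kappa)+O(\rho^2),\qquad|\psi_v^\sharp|\lesssim\rho^{-1},\qquad|G|+\rho^3|G_v|\lesssim1.$$
The constants depend on $n$ only during a time interval of length $O(\kappa)$.

Extend the coefficients constantly in $v$ outside the cusp. Extend the initial values of $p$ constantly outside a small interval around $\gamma_1$. Then $X=p_v$ satisfies
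$$LX=O(\rho^{-3})+O(1)X+O(\rho^2)X^2,$$
and initially $X=O(\xi_0^{-2})$ by Proposition 4. Since $\xi_0$ is small, a continuity argument gives $p\asymp1$ and $|p_v|\lesssim\rho^{-2}$ throughout.

With $x_k=\delta2^{-|k|}$, define the remaining defects
$$d_k^2=\frac{\psi_u}p(\mathcal N_k)-\mu_0,\qquad d_k^3=\tau_k(0),\qquad d_k^4=\frac{\tau_k(x_k)-\tau(x_k)-\tau_k(0)}{x_k}.$$

**The shells.** Let $\beta_0=1+\sum\chi_k\overline{d_k^2}/\mu_0$ and $Y=\beta_0p/\bar\psi^\sharp$. Divide the velocity of the field by $|\beta_0|^2$, and use $c$ and $L$ for the resulting flow. In the cusp, for every state,
$$Y=\frac{1+O(\rho)}{\mu_0(\xi-i\kappa)},\qquad c=c_0(\xi^2+\kappa^2)(1+O(\rho)).\tag{5.3}$$

A trajectory that leaves $\mathcal D$ near $\mathcal N_k$, at $\xi=\kappa s$ after rescaling, receives the label $y=1-c_0(s^3/3+s)$. *Shell $k$* consists of the trajectories with $|y|\le2y_0$.

Followed backwards, these trajectories stay in the cusp by (5.3). Since $|c_v|\lesssim1$, they reach $\xi=-\xi_0$ within $O(\delta)$ of $\gamma_1$. They follow $\gamma_1$ into the tube and remain there. Define
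$$Q=\sum_kQ^{(k)},\qquad Q^{(k)}=\eta\lambda_k^{\ell+1}\int_{-\infty}^yn_k,$$
extending $Q^{(k)}$ constantly on both sides of its shell.

Choose a point $x_e\ll r_0$ where $\gamma_1$ meets a slice, and choose $x_+$ with $x_+<x_e<\tau(x_+)$. Let $\Omega$ be the union of the shells and, in each period, the region between $x=-2r_0$ and the trajectory starting at $x_+$. For fixed $u$, the set $\Omega$ consists of boundedly many intervals, separated by gaps of size $\gtrsim1$. On $\Omega$,
$$\rho|Y|+\rho^2|Y_u|+\rho^3|Y_v|\lesssim1,\qquad c\asymp\rho^2,\qquad\rho^{-1}|c_u|+|c_v|\lesssim1.\tag{5.4}$$

**The corrections.** On shell $k$ put $\varpi=(y_v/(r^4p))^{1/2}$ and
$$z_0=\big(\eta\lambda_k^{\ell+1}n_k(y)\big)^{1/2}\varpi,\qquad\mathcal T^{-1}F=-\varpi\int_u^{\rm exit}\frac F{4p\varpi}\,du'.$$
The integral is taken along trajectories with $|y|\le y_0$, and both functions are zero elsewhere. In the unscaled variables, $\varpi(u)/\varpi(u')\lesssim|u'/u|^{3/2}$ for later $u'$. So $\mathcal T^{-1}$ gains a factor $h$ in $L^\infty$.

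Let $\theta=1/100$, and let $P$ be a smoothing operator at scale $h^\theta$. It is obtained in each period by extension across $\partial\mathcal D$ and convolution with a kernel whose higher moments vanish. We cut it off near the axis and for $|t|\ge2|t_0|$. Thus
$$\|PF\|_{W^{m+j}}\lesssim h^{-\theta j}\|F\|_{W^m},\qquad\|F-PF\|_{W^m}\lesssim h^{\theta j}\|F\|_{W^{m+j}},$$
the second for $F$ supported in $\mathcal D'$ and $t$ close to $0$.

Solve
$$z=z_0+i\mathcal T^{-1}\Box Pz\tag{5.5}$$
by a Neumann series in $L^\infty$. Define $\mathfrak s_1$ and $Q_1$ by applying $P$ to the expressions in (2.2) and (2.4), using $Pz$ in the term $\operatorname{Im}(\bar z\partial_tz)$. Both are $O(h^{1/2})$ in $W^5$. By the choice of $t_0$, both have $W^5$ norm at most $\kappa$.

In this definition of $\mathfrak s_1$ and $Q_1$ only, replace $y_v$ by a backward difference quotient with step $e^{-1/\lambda_k}$. The corrections are then continuous under uniform convergence of the flow.

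**The output.** Let $\psi'$ be the solution (2.5) with source $YQ_u+\mathfrak s_1$. Put
$$a'=a-\mathcal M^{-1}(d_k)_k,\qquad f'=\psi'-\psi_a,$$
$$g'=\operatorname{Re}\big(\bar\psi^\sharp(f_v'-YQ)\big)-pQ_1\quad\text{on }\Omega.$$
Extend $g'$ linearly in $v$ across the gaps, and constantly outside.

**Proposition 7.** *This map has a fixed point.*

*Proof.* **The defects.** We claim that
$$\|(d_k)-\mathcal Ma\|_{\ell^\infty}\le o_{\delta\to0}(\delta)+o(1).$$
For $d^1$ and $\psi_u(\mathcal N_k)$ this follows from (5.2).

In the tube and on compact parts of $\gamma_1$, the coefficient perturbation due to $a$ is $O(\delta)$ in $C^2$. The rest is $O(\delta^2)+o(1)$ in the Lipschitz norm in $v$, and $x_k\le\delta$. So the claim there follows by linearizing (5.1) and its $x$-derivative.

Near the node, along $\gamma_1$, we have $\frac d{du}(p-p_0)=O(\delta+|p-p_0|)$ for $|\xi|\ge\kappa^{1/2}$. The remaining part contributes $o(1)$. Hence the interval $|\xi|\le\xi_1$ contributes $O(\xi_1\delta)+o(1)$, for any $\xi_1>0$. This proves the claim, and so $\|a'\|_{\ell^\infty}\le\delta$.

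**The radiation.** Put
$$I_k^j=\int_{-\infty}^u(c^{-1}L)^jY\,Q_u^{(k)}\,du',\qquad I^j=\sum_kI_k^j,\qquad\mu=\kappa^3\lambda_k.$$
By (5.4), for $j=0,1$,
$$|I_k^j|\lesssim\mu^{\ell-1-j}(1+|v|/\mu)^{-1/3-j}.$$
For $\lambda_k<1$, the function $I_k^j$ is supported where $|v|\gtrsim1$. Consequently both $I_k^j$ and $(\partial^je[n_k]^\mu)(v-2\kappa^3|u|)$ are bounded by
$$C\min(\mu^{1/4},\mu^{-1/12})\,\omega^{-1/3-j},$$
which is summable in $k$.

For fixed $\mu$, shell $k$ meets the relevant incoming rays at $\xi=O(\kappa)$ in its own units. There (5.3) holds, $Lp=O(1)$, and $L\psi^\sharp=\psi_u(\mathcal N_k)+O(\kappa)$. Changing variables from $u'$ to $y$ shows that $I_k^j-\partial^je[n_k]^\mu\to0$, uniformly in the state. Therefore
$$I^j-H_a^{(j)}(v-2\kappa^3|u|)=o(\omega^{-1/3-j}),\qquad j=0,1.\tag{5.6}$$

In $\tilde I$, a shell with $\lambda_k\ge1$ carries an extra factor $\lambda_k^{-1}$. Hence $\tilde I=O(\eta\omega^{-1/3})$. The contribution of $\mathfrak s_1$ is $O(\kappa)$. Differentiating (2.5) and using (2.7), we obtain
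$$f'=o(1),\qquad f_v'=o(\omega^{-1/3}),\qquad f_{vv}'-YQ_v=o(\omega^{-4/3}).\tag{5.7}$$

The derivative $f_u'$ consists of four kinds of terms:

- $I(u,u)-H_a(u)$, which is $o(1)$ in the Lipschitz norm;
- integrals of $I-H_a$ and $\tilde I$ against smooth kernels, which are $o(1)$ and vary by $o(\rho)$ near the node;
- a term $O(\kappa^2)$ from the shift in $\psi_a$;
- the term $-\int_u^vcYQ_v\,dv'=O(\eta)$.

In the last term, the shell passing the node contributes $O(\eta\rho)$. By (2.7), the other shells contribute a function of $u$ with Lipschitz constant $O(\eta)$. So the norm of $f'$ in (5.2) is $o(1)$.

By (5.4), (5.7) and $Q=O(\eta)$, the norm of $g'$ is also $o(1)$. Here the density $Q_v$ appears only in the combination $f_{vv}'-YQ_v$. Thus states are mapped to states.

**Compactness.** Give $a$ the product topology, $f$ the $C^1_{\rm loc}$ topology, and $g$ the local weak-$*$ topology. The flows depend continuously on the state, because $g$ is uniformly Lipschitz in $v$ and (5.1) is damped.

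For fixed $\kappa$, (2.5) and (2.7) bound $f'$ in $W^2$. So the map is continuous and has relatively compact image. The Schauder–Tychonoff theorem applies. ∎

At a fixed point all defects vanish. Hence $\psi^\sharp=\psi=\psi'$ and $Y=p/\bar\psi$. One trajectory $\gamma^*$ passes through $x=0$ on every slice, and all shells lie to its right.

Let $\Omega^+$ be the part of $\Omega$ to the right of $\gamma^*$. With the smoothed terms $\mathfrak s_1$ and $Q_1$, equation (2.2) holds on $\mathcal D$ and (2.3) holds on $\Omega^+$.

## 6. The fixed point is a smooth approximate solution

**Lemma 8.** *On $\mathcal D$ we have $|b|\asymp|t|^{-13/12}$, with constants depending on $\kappa$.*

*Proof.* Outside a small fixed neighbourhood of the nodes, $b$ is within $O(\delta)$ of the reference wave. This follows from (5.6), (5.7) and (2.6).

Near $\mathcal N_0$,
$$\psi(u,0)=\alpha_0(\xi+i\kappa)+O(\xi^2+\kappa^2),\qquad\alpha_0=\mu_0p(\mathcal N_0)>0.$$
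For $|v|\le\kappa^2$ we have $\psi(u,v)-\psi(u,0)=O(\kappa^{4/3})$, so $|\psi|\gtrsim\kappa$.

The proof of (5.6), applied at scale $|v|$, gives $I^0=H_a(v)+o(|v|^{\ell-1})$ for $v\le-\kappa^{5/2}$. Also $\psi_v=I^0+O(1)$ and $\operatorname{Im}H_a\asymp-|v|^{\ell-1}$.

So for $v\le-\kappa^2$, up to an error $o(\kappa)$, the difference $\psi(u,v)-\psi(u,0)$ has modulus $\lesssim|v|^\ell$ and imaginary part $\gtrsim|v|^\ell$. This has the same sign as $\alpha_0\kappa$, and again $|\psi|\gtrsim\kappa$. ∎

**Lemma 9.** *Over $j$ periods, the flow in the tube part of $\Omega^+$ distorts $x$-distances by at most a factor $C(1+j)^C$. A shell $j$ periods from its exit lies within $O(1/j)$ of $\gamma^*$.*

*Proof.* We first gain one derivative along the flow, uniformly in $\kappa$. Put $\alpha=\psi_v-YQ$ and $\beta=\psi_u+cYQ$, so that $L\psi=\beta+c\alpha$. From (2.2), (2.7), (5.4) and (5.7),
$$\rho|\alpha|+\rho^2|\alpha_u|+\rho^4|\alpha_v|+|\beta_u|+\rho|\beta_v|\lesssim1.$$
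Hence $L^2\psi=O(1)$. Since $G=\operatorname{Re}(\bar\psi\alpha)-|\psi|^2/r-pQ_1$, also $L^2p=O(\rho^{-1})$.

It follows that $(c^{-1}L)^2Y=O(\rho^{-7})$, and that the terms containing $L^2\psi$ or $L^2p$ are of lower order when $\rho=O(\kappa)$. Thus (5.6) also holds for $j=2$.

Let $\Delta x$ denote the distance to $\gamma^*$. A shell of depth $j$ has mass $O(\eta\Lambda^{-(\ell+1)j})$, while its distance to $\gamma^*$ is at least a constant times $\Lambda^{-\varepsilon j}$. So $Q\lesssim\eta\,\Delta x$.

By (2.7) and (5.6), the functions $f$, $f_v$ and $f_{vv}-YQ_v$ therefore differ from their values on $\gamma^*$ by $o(1)\Delta x$. Moreover,
$$G_v=|\psi_v|^2+\operatorname{Re}\big(\bar\psi(\psi_{vv}-YQ_v)\big)-p_vQ-\partial_v\big(pQ_1+|\psi|^2/r\big).\tag{6.1}$$

Compare the equation for $\pi_x$ along any trajectory with the same equation along $\gamma^*$. The damping in (5.1) gives $\big|\pi_x-\pi_x|_{\gamma^*}\big|\lesssim\delta\,\Delta x$. Hence
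$$\tau_k'(x)-\tau'(x)=\tau_k'(0)-1+O(\delta x).$$

The conditions $d_k^3=d_k^4=0$ now force $\tau_k'(0)=1+O(\delta x_k)$. Therefore
$$\tau_k(x)\ge(1-C\delta x_k)x+\tfrac12x^2,\qquad|\tau_k'(x)-1|\lesssim x+x_k.$$
Since $\sum x_k\le3\delta$, the $j$-th backward iterate is $O(1/j)$. Multiplying the derivatives along the orbit gives the distortion bound. ∎

From now on, constants may depend on all the parameters.

**Proposition 10.** *There are smooth radial fields $(\phi_a,b_a,A_a)$ on $\mathcal D$, for $t$ near $0$, that solve (1.1) up to errors which are flat with all derivatives. They have the following properties.*

- *$b_a=b$ and $\phi_a=z_\infty e^{i\Theta}$, with $z_\infty$ supported in the closure of the sets $|y|\le y_0$.*
- *$d\Theta+A_a=U$ on the shells.*
- *$z_\infty$, $b$, $U$ and $E$ belong to every $W^m$.*

*Proof.* Suppose $p,Q\in W^m$ and $\psi\in W^{m+1}$, with $p$ considered on $\Omega^+$ and $\psi$ on $\mathcal D'$. This is known for $m=1$. We gain one derivative in four steps.

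*Step 1: $\mathfrak s_1,Q_1\in W^{m+3}$.* This is known for $m\le2$, so let $m\ge3$. By Lemma 9, derivatives of the labels grow polynomially in the depth of the shell, while the masses decay exponentially. Thus $z_0\in W^{m-1}$, and the difference quotient changes it only by a flat term.

The operator $\mathcal R=i\mathcal T^{-1}\Box$ preserves the support in $y$, loses two derivatives, and gains a factor $h$. Substitution in (5.5) gives, in $L^\infty$,
$$z=\sum_{2j\le m-1}\mathcal R^jz_0+O\big(h^{1/2+\theta(m-1)}\big).\tag{6.2}$$
After applying $P$, the remainder is $O(h^{1/2-4\theta})$ in $W^{m+3}$. The $j$-th term is $O(h^{j-\theta(2j+4)})$ in that space. The term $\operatorname{Im}(\bar z\partial_tz)$ in $Q_1$ already carries a factor $h$. This proves the step.

*Step 2: $\psi_{vv}-YQ_v\in W^m$.* By induction on (2.7), both integrals there belong to $W^m$ when $Z,Q,c$ do. We have $Lp,L\psi\in W^m$, so this applies to $Z=c^{-1}LY$. Now use (2.5).

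*Step 3: $p\in W^{m+1}$.* By (6.1), $X=p_v$ satisfies $LX=\Phi(X)$, where $\Phi$ is a quadratic polynomial with $W^m$ coefficients and $\partial_X\Phi=-2c_v$.

The derivative $\partial_v^jX$ has homogeneous coefficient $-(j+2)c_v$. By Lemma 9, after rescaling the corresponding propagator is at most $e^{-\varepsilon\Delta\sigma}$ times a polynomial in $\Delta\sigma$. Subtract the equations along neighbouring trajectories and integrate from $\sigma=-\infty$. Inductively, $X,\dots,\partial_v^{m-1}X$ are Lipschitz in $v$. The $u$-derivatives follow from the equation.

*Step 4.* Now $c\in W^{m+1}$, so $Q\in W^{m+1}$ as in Step 1. Then (2.5) and (2.7) give $\psi\in W^{m+2}$.

This closes the induction. Smoothness of $b$ at the axis follows from (2.6).

Let $z_\infty$ be a Borel sum of $\sum\mathcal R^jz_0$, formed with cutoffs in $t$. It solves (2.1) up to a flat error. By (6.2), $\mathfrak s_1$ and $Q_1$ agree up to flat errors with the expressions in (2.2) and (2.4) for $z_\infty$. Interpolation gives flatness of all derivatives.

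Choose $A_a$ with zero radial component and $r^4E=Q+Q_1$. By (2.3), the form $U-A_a$ is closed on each shell, which defines $\Theta$. The function $z_\infty$ vanishes to infinite order on $\gamma^*$, so $\phi_a$ is smooth. The remaining Maxwell equation follows, up to a flat error, from the Gauss law and charge conservation. ∎

## 7. The exact solution

Let $\chi=\chi(r/|t|)$ be supported in the interior of $\mathcal D$ and equal to $1$ for $r\le(1+\vartheta)|t|$, for some $\vartheta>0$. In the next lemma, $\phi$, $b$ and $D$ refer to the approximate solution.

**Lemma 11.** *Let $(\dot\phi,\dot b,\dot A,\dot E)$ be radial and vanish for $t$ near $0$, with the first three supported in $\operatorname{supp}\chi$. Put $\dot F=\dot E\,dt\wedge dr$, and let $\dot J$ be the linearized current. Suppose that $\dot A_t=0$, $d\dot A=\chi\dot F$, and*
$$\begin{aligned}
(D^\alpha D_\alpha-|b|^2)\dot\phi+2i\dot A\cdot D\phi+i(\operatorname{div}\dot A)\phi-2\operatorname{Re}(\bar b\dot b)\phi&=\mathcal F_1,\\
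\Box\dot b-|\phi|^2\dot b-2\operatorname{Re}(\bar\phi\dot\phi)b&=\mathcal F_2,\\
\partial^\beta\dot F_{\alpha\beta}+\dot J_\alpha&=\mathcal F_{3,\alpha}.
\end{aligned}$$
*Then, for a fixed $C$ and in unscaled variables,*
$$\big\|(\dot\phi,\partial\dot\phi,\dot b,\partial\dot b,\dot A,\dot E)(t)\big\|_{L^2}\lesssim\int_t^0|s|^{-C}\|\mathcal F(s)\|_{L^2}\,ds.$$

*Proof.* Rescale each dyadic time interval to unit size by the scaling of (1.1). Then $z=z_\infty=O(1)$ and $b,U,E=O(N)$ with all derivatives, while $|b|\gtrsim N$, where $N\asymp1/h$. It suffices to find an energy whose growth on such an interval is bounded independently of $N$.

Extend $b$ and $U$ smoothly to all $x$, keeping $U\cdot U=-|b|^2\neq0$. Arrange that the unit timelike vector $T=U^\sharp/|b|$ equals $\partial_t$ near the axis and for large $r$.

*A basic inequality.* Suppose
$$(\Box+i\mathcal T)Z=\operatorname{div}\mathbf q+\mathcal F\qquad\text{or}\qquad\Box Z=\operatorname{div}\mathbf q+\mathcal F.$$
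Multiply by $\overline{\mathcal TZ}/(2|b|)=T\bar Z+O(1)\bar Z$ and take real parts. The large term $i\mathcal TZ$ drops out. Also $(\operatorname{div}\mathbf q)\,T\bar Z$ equals $(T\mathbf q)\cdot\nabla\bar Z+O(|\mathbf q||\partial Z|)$, plus the divergence of a vector of size $O(|\mathbf q||\partial Z|)$.

So there is an energy $\mathcal E(Z)\asymp\|(Z,\partial Z,\mathbf q)\|_{L^2}^2$ with
$$|\mathcal E'|\lesssim\mathcal E+\mathcal E^{1/2}\|(\mathcal F,T\mathbf q)\|_{L^2}.\tag{7.1}$$

*Gauge.* Solve a transport equation along $T$, backwards from zero, for a function $\lambda$ such that $\dot U=\dot A+d\lambda$ satisfies
$$U\cdot\dot U+\operatorname{Re}(\bar b\dot b)=0.$$
Cartan's formula for the Lie derivative gives
$$|T\dot U|\lesssim|\dot U|+|\dot E|+|\dot b|+|\partial\dot b|.\tag{7.2}$$
The function $\varphi=\dot\phi-i\lambda\phi$ satisfies
$$(D^\alpha D_\alpha-|b|^2)\varphi=-ie^{i\Theta}\big(\operatorname{div}(z\dot U)+\dot U\cdot\nabla z\big)+\mathcal F_1',$$
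where $\mathcal F_1'-\mathcal F_1$ is $\lambda$ times a flat function.

*Decomposition.* Let $z^{(k)}$ be the part of $z$ in shell $k$. Solve backwards from zero
$$(\Box+i\mathcal T)Z_k=-i\operatorname{div}(z^{(k)}\dot U)-i\dot U\cdot\nabla z^{(k)}.$$
Let $\zeta_k$ be a function of the label, equal to $1$ for $|y|\le y_0$ and supported in shell $k$. Then $T\zeta_k=0$. So $Z_*=\varphi-e^{i\Theta}\sum\zeta_kZ_k$ satisfies
$$(D^\alpha D_\alpha-|b|^2)Z_*=\mathcal F_1'-e^{i\Theta}\sum_k\big(2\nabla\zeta_k\cdot\nabla Z_k+Z_k\Box\zeta_k\big),\tag{7.3}$$
with no factor $N$ on the right.

Let $j_k\ge1$ be the depth of shell $k$. By Lemma 9, two derivatives of $\zeta_k$ are bounded by $Cj_k^{C_0}$. Also $z^{(k)}$ and its derivatives decay faster than any power of $j_k$. Use the energy
$$\mathfrak E=\sum_kj_k^{2C_0}\mathcal E(Z_k)+\|(DZ_*,bZ_*)\|_{L^2}^2+\mathcal E(\dot b)+\int T^0\big(|\dot U|^2+\dot E^2\big).$$
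The first sum is estimated by (7.1) and (7.2). The second term is estimated by the ordinary energy identity for (7.3), since $|E|+|\partial b|\lesssim|b|$.

*The remaining fields.* The decomposition gives
$$\dot J=2\operatorname{Re}(\bar\phi\varphi)U+\mathbf j,\qquad\|\mathbf j\|_{L^2}\lesssim\mathfrak E^{1/2}.$$
The component of the Maxwell equation orthogonal to $T$ therefore gives
$$|T\dot E|\lesssim|\dot E|+|\mathbf j|+|\mathcal F_3|.$$
The component along $T$ gives
$$2\operatorname{Re}(\bar\phi\dot\phi)\,b=\partial^\beta\Big(\frac b{|b|}T^\alpha\dot F_{\alpha\beta}\Big)+O(|\dot E|+|\mathbf j|+|\mathcal F_3|).$$
So (7.1) applies to $\dot b$ as well. Altogether,
$$|\mathfrak E'|\lesssim\mathfrak E+\mathfrak E^{1/2}\|(\mathcal F_1',\mathcal F_2,\mathcal F_3)\|_{L^2}.$$

Iterating over dyadic intervals loses a fixed power of time. We recover $\dot A$ from $\dot E$, then $\lambda$ from its transport equation, and then $\dot\phi$, losing further fixed powers. The flat multiple of $\lambda$ is absorbed by Gronwall's inequality. ∎

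*Proof of Theorem 2.* Let $\mathfrak e_1,\mathfrak e_2,\mathfrak e_3$ be the flat errors in the two wave equations and in the Gauss law. Let $t_l\uparrow0$. Let $\chi^l$ be $\chi$ times a time cutoff that equals $1$ for $t\le2t_l$ and $0$ for $t\ge t_l$.

Solve backwards from zero data at $t_l$ for $(\phi,b,A)=(\phi_a,b_a,A_a)+(\dot\phi,\dot b,\dot A)$:
$$D^\alpha D_\alpha\phi-|b|^2\phi=(1-\chi^l)\mathfrak e_1,\qquad\Box b-|\phi|^2b=(1-\chi^l)\mathfrak e_2,$$
$$\dot A_t=0,\qquad\partial_t\dot A_r=\chi\dot E,\qquad r^{-4}\partial_r(r^4\dot E)=J_{a,t}-J_t-\chi^l\mathfrak e_3.$$
The last equation gains one derivative for the radial vector field $\dot E\,x/r$. So this is a locally well-posed semilinear system in the norms
$$X_m=\|(\dot\phi,\dot b,\dot A)\|_{H^{m+1}}+\|\partial_t(\dot\phi,\dot b)\|_{H^m},\qquad m\ge3.$$

By finite propagation speed, $(\dot\phi,\dot b,\dot A)$ is supported in $\operatorname{supp}\chi$. Since $\operatorname{div}J=(1-\chi^l)\operatorname{Im}(\bar\phi\mathfrak e_1)$, the other Maxwell equation holds up to a flat multiple of $1+X_0$. Thus Lemma 11 applies, with $\mathcal F$ consisting of flat terms and nonlinear terms.

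Now commute with $m$ spatial derivatives and use the covariant energy. At top order, the only linear couplings are $(\operatorname{div}\dot A)\phi_a$ and $\operatorname{Im}(\bar\phi_aD_t\dot\phi)$. Their coefficient is $|\phi_a|\lesssim|t|^{-1}$, so Gronwall's inequality loses only a power of time. All other linear terms are of lower order, with polynomially bounded coefficients.

Induction on $m$, starting from Lemma 11, and the tame product estimate give
$$X_m(t)\le C_m\int_t^0|s|^{-C_m}\Big[\mathfrak f_m(s)(1+X_m)+(X_3+X_3^2)X_m\Big]ds,\qquad m\ge3,$$
with $\mathfrak f_m$ flat and independent of $l$.

After decreasing $|t_0|$, a bootstrap gives $X_3\le|t|^{C_3+1}$ on $[t_0,0)$. The inequality then shows that $X_3$ is flat, and then that every $X_m$ is flat, uniformly in $l$.

A subsequence converges smoothly on compact sets. Where $\chi=1$, the limit satisfies both wave equations and the Gauss law. Charge conservation and regularity at the axis give the remaining Maxwell equation. The stated bounds follow from Lemma 8 and Proposition 10. ∎

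## 8. Proof of Theorem 1

Regard the solution of Theorem 2 as a solution of (MKG) on $\mathbb R^{1+n}$. Multiply its data at time $t_0$ by a cutoff supported in $|x|<(1+\vartheta)|t_0|$ and equal to $1$ on $|x|\le(1+\vartheta/2)|t_0|$.

The defect in the Gauss law is smooth and compactly supported in the exterior domain $|x|>|t_0|$. Add a distant charged bump to $(\phi,D_0\phi)$ so that the defect has integral zero.

On a connected open set, a $C_c^\infty$ function of integral zero is the divergence of a $C_c^\infty$ vector field. Correct the electric field by such a vector field. We obtain smooth compactly supported data that satisfy the constraint and are unchanged on $|x|\le|t_0|$.

Suppose these data had a smooth solution on $[t_0,0]\times\mathbb R^n$. By local uniqueness, it would be gauge equivalent to our solution in the cone $|x|\le|t|$. But the gauge-invariant quantity $F_{06}+iF_{07}=\partial_tb$ is unbounded along $x=0$, because $|b(t,0)|\asymp|t|^{-13/12}$. This is a contradiction.

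Finally, the scaling $(A,\phi)\mapsto\lambda(A,\phi)(\lambda\,\cdot)$ multiplies the energy by $\lambda^{4-n}$, so the energy can be made arbitrarily small. ∎
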